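# Trails, electrical flows, and the exact threshold in Jaeger's circular flow problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph with no odd edge-cut of size less than $k$ has circular flow number less than $2k/(k-2)$. In particular, every $(4p+2)$-edge-connected graph has a modulo $(2p+1)$-orientation. The best previous bound was $6p$. Together with known counterexamples, this determines the optimal edge-connectivity for every $p\ge5$ and the optimal odd-edge-connectivity for every $p\ge3$.

## 1. The problem and the results

Graphs are finite and may have loops and parallel edges. For $X\subseteq V(G)$, let $d(X)$ be the number of edges with exactly one end in $X$. A graph is *odd-$k$-edge-connected* if $d(X)\ge k$ whenever $d(X)$ is odd. It need not be connected. A vertex is *odd* or *even* according to its degree.

Fix a reference orientation. For $\theta\in\mathbb R^E$, let $\partial\theta(v)$ be the sum of $\theta$ over edges leaving $v$ minus its sum over edges entering $v$. Reversing an edge and negating its value leaves $\partial\theta$ unchanged.

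A *circular $r$-flow* is a function $f\in\mathbb R^E$ with $\partial f=0$ and $1\le|f_e|\le r-1$ for all $e$. The *circular flow number* $\phi(G)$ is the least such $r\ge2$. A *modulo $(2p+1)$-orientation* is an orientation in which out-degree and in-degree are congruent modulo $2p+1$ at every vertex. It exists if and only if $\phi(G)\le2+1/p$ [2].

**Problem.** Determine the least $\lambda(p)$ such that every $\lambda(p)$-edge-connected graph has a modulo $(2p+1)$-orientation. Determine also the least odd number $\lambda_o(p)$ that has this property for odd-edge-connectivity.

### Previous results

The literature is quoted from memory, and these are the best bounds I know.

- Jaeger [2] conjectured $\lambda(p)\le4p$, and Zhang [3] conjectured $\lambda_o(p)\le4p+1$. The case $p=1$ is Tutte's 3-flow conjecture, and the case $p=2$ implies his 5-flow conjecture.
- Thomassen [4] proved that $\lambda(p)$ is finite.
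- Lovász, Thomassen, Wu and Zhang [5] proved $\lambda(p)\le6p$ and $\lambda_o(p)\le6p+1$.
- Han, Li, Wu and Zhang [6] disproved the conjectures of Jaeger and Zhang. They constructed graphs with no modulo $(2p+1)$-orientation that are $4p$-edge-connected for each $p\ge3$, and $(4p+1)$-edge-connected for each $p\ge5$.

Thus even the leading constant, between 4 and 6, was unknown.

### New results

**Theorem 1.** Let $k\ge3$ be odd and let $N\ge2$. If $G$ is odd-$k$-edge-connected and has at most $N$ odd vertices, then
$$\phi(G)\le\frac{2kN}{(k-2)N+2}<\frac{2k}{k-2}.$$

The first bound is attained, for example, by $K_4$ and by the Petersen graph, where it equals 4 and 5.

**Theorem 2.** For every $p\ge1$, every odd-$(4p+3)$-edge-connected graph has a modulo $(2p+1)$-orientation. Hence so does every $(4p+2)$-edge-connected graph. Moreover,
$$\lambda_o(p)=4p+3\quad(p\ge3),\qquad \lambda(p)=4p+2\quad(p\ge5).$$

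**Corollary 3.** The bounds in the last column hold.

| Setting | Previous bound | New bound |
|---|---|---|
| Bridgeless graphs | $\phi\le6$ [7] | $\phi<6$ |
| 4-edge-connected graphs | $\phi\le4$ [2] | $\phi<10/3$ |
| 6-edge-connected graphs | $\phi\le3$ [5] | $\phi<14/5$ |
| Edge-connectivity forcing $\phi<2+1/p$ | $6p+2$ [8, 9] | $4p+2$ |
| Odd-girth forcing a planar graph to have a homomorphism to $C_{2p+1}$, $p\ge3$ | $6p+1$ [5]; 17 for $p=3$ and 23 for $p=4$ [10] | $4p+3$ |

The third row proves the conjecture of Li, Thomassen, Wu and Zhang [8] that every 6-edge-connected graph has $\phi<3$.

**Theorem 4.** Let $G$ have $q\ge2$ edge-disjoint spanning trees, and let $a:V\to\mathbb Z$ satisfy $\sum_v a(v)\equiv|E|\pmod q$. Then $G$ has an orientation in which every vertex $v$ has out-degree congruent to $a(v)$ modulo $q$. For odd $q$, having $q-1$ such trees is not sufficient.

For $q=3$, four trees were known to suffice [11].

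### Method and credit

Král', Máčajová, Mazák and Sereni [1] construct circular edge-colorings by propagating labels along trails. Their key idea is to build the trails by linking pairs of edges, one vertex at a time. A global requirement on the trails then reduces to a lemma about a single vertex.

Section 2 resembles this scheme and uses its terminology. In [1], links are made at odd vertices and must not create a closed trail. Here they are made at even vertices and must not create a small odd cut. The single-vertex lemma needed for this is a case of Zhang's splitting lemma [3], and I include a proof. The trails then form a graph of minimum degree at least $k$, however small the even cuts of $G$ are.

Section 3 supplies the values carried by the trails. This is the new ingredient, and it has no counterpart in [1]. It borrows two tools from other areas:

- maximum-entropy weights on spanning trees [12], a case of the Barthe–Forster scaling of vectors;
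- an extremal choice for a quadratic form, as in Bang's solution of the plank problem [13].

Theorem 4, and with it the bound $\lambda(p)\le4p+2$, needs no trails. Theorem 1 and the determination of $\lambda_o$ use both ingredients.

## 2. Linking edges into trails

To *link* two distinct edges $va$ and $vb$ at $v$ is to replace them by one edge $ab$, which is a loop if $a=b$. This preserves the parity of every degree. We repeatedly use the fact that $d(X)$ has the same parity as the number of odd vertices in $X$.

**Lemma 5.** Let $k$ be odd, let $G$ be loopless and odd-$k$-edge-connected, and let $v$ have positive even degree. Then some two edges can be linked at $v$ so that the graph remains odd-$k$-edge-connected.

*Proof.* Every cut has a side $X$ that avoids $v$. Linking $va$ and $vb$ lowers $d(X)$ by 2 if $a,b\in X$, and otherwise leaves it unchanged. Call $X\subseteq V\setminus\{v\}$ *tight* if $d(X)=k$. If the lemma fails, then for any two edges $va,vb$, some tight set contains both $a$ and $b$.

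Choose a tight set $X$ joined to $v$ by as many edges as possible. There is an edge $va$ with $a\in X$. There is also an edge $vb$ with $b\notin X$, since otherwise $d(X\cup\{v\})=k-\deg v$ would be odd and less than $k$. Let $Y$ be a tight set containing $a$ and $b$.

Suppose $d(X\cap Y)$ is odd. Then $d(X\cup Y)$ is also odd, so both are at least $k$. Since
$$d(X\cap Y)+d(X\cup Y)\le d(X)+d(Y)=2k,$$
the set $X\cup Y$ is tight. It has more edges to $v$ than $X$ does, a contradiction.

Hence $d(X\cap Y)$ is even, so $d(X\setminus Y)$ and $d(Y\setminus X)$ are odd. Let $t$ count the edges between $X\cap Y$ and $V\setminus(X\cup Y)$. The edge $va$ shows that $t\ge1$. Therefore
$$2k=d(X)+d(Y)=d(X\setminus Y)+d(Y\setminus X)+2t\ge2k+2,$$
again a contradiction. ∎

**Lemma 6.** Let $k$ be odd and let $G$ be odd-$k$-edge-connected. Then $E(G)$ can be partitioned into closed and open trails with the following properties.

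1. Each open trail joins two distinct odd vertices.
2. Let $G^\circ$ be the graph on the odd vertices of $G$ with one edge joining the ends of each open trail. Then $G^\circ$ is odd-$k$-edge-connected and all its degrees are odd.

*Proof.* Start with each edge as its own trail, and maintain a graph whose edges represent the current trails. Whenever this graph has a loop, declare the corresponding trail closed and remove the loop. This changes no cut and no degree parity. If there is no loop and some even vertex has positive degree, link two edges there by Lemma 5 and concatenate their trails.

Each step reduces the number of edges, so the process stops. At that point all even vertices are isolated, and deleting them gives $G^\circ$. ∎

## 3. Every dense graph has a contractible part

Let $s>0$ and $\beta:V\to\mathbb R$. An *$s$-solution for $(G,\beta)$* is a function $\theta\in\mathbb R^E$ such that
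$$|\theta_e|\le s\quad(e\in E),\qquad \partial\theta(v)\equiv\beta(v)\pmod 1\quad(v\in V).$$

The graph $G/X$ is obtained by deleting the edges with both ends in $X$ and identifying $X$ to one vertex. The function $\beta/X$ takes the value $\sum_{v\in X}\beta(v)$ at that vertex and agrees with $\beta$ elsewhere.

**Proposition 7.** Suppose $G$ has $n\ge2$ vertices and at least $(n-1)/(2s)$ non-loop edges. Then there is a set $X\subseteq V$ with $|X|\ge2$ such that, for every $\beta$, every $s$-solution for $(G/X,\beta/X)$ extends to an $s$-solution for $(G,\beta)$.

*Proof.* Loops do not affect $\partial$, so assume there are none. Let $m(Y)$ be the number of edges with both ends in $Y$.

**Step 1: the choice of $X$.** Choose an inclusion-minimal set $X$ with
$$|X|\ge2\quad\text{and}\quad 2s\,m(X)\ge|X|-1.$$
Such a set exists because $V$ satisfies both conditions. Write $H=G[X]$ and $F=E(H)$, and put
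$$\rho=\frac{|X|-1}{|F|}\le2s.$$
By minimality,
$$\rho\,m(Y)<|Y|-1\qquad\text{for all }Y\subsetneq X\text{ with }|Y|\ge2.\tag{1}$$

For $A\subseteq F$, let $\operatorname{rk}A$ be $|X|$ minus the number of components of $(X,A)$. If $A\neq\emptyset$ and $(X,A)$ is disconnected, summing (1) over its nontrivial components gives $\rho|A|<\operatorname{rk}A$. This inequality fails for $A=F$, so $H$ is connected. If $(X,A)$ is connected and $A\ne F$, then $\rho|A|<|X|-1=\operatorname{rk}A$.

Consequently there is $\gamma>0$ such that
$$\operatorname{rk}A-\rho|A|\ge\gamma\qquad\text{whenever }\emptyset\ne A\subsetneq F.\tag{2}$$

**Step 2: the choice of conductances.** Fix a root $x_0\in X$. For an edge $e\in F$ directed from $u$ to $w$, let $b_e\in\mathbb Z^{X\setminus\{x_0\}}$ be $\mathbf 1_u-\mathbf 1_w$ with the root coordinate deleted. For $y\in\mathbb R^F$, put
$$c_e=\exp(y_e),\qquad L=\sum_{e\in F}c_e\,b_eb_e^{\mathsf T}.$$
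The matrix $L$ is positive definite because $H$ is connected. We claim that $y$ can be chosen so that
$$c_e\,b_e^{\mathsf T}L^{-1}b_e=\rho\qquad\text{for every }e\in F.\tag{3}$$

Consider the smooth function
$$\Psi(y)=\log\det L-\rho\sum_{e\in F}y_e.$$
Since $\rho|F|=|X|-1$, adding the same constant to all coordinates of $y$ leaves $\Psi$ unchanged. We may therefore restrict attention to the closed set where $\min_e y_e=0$.

Let $M=\max_e y_e$ and $A_t=\{e:y_e>t\}$. For $0\le t<M$, the set $A_t$ is a nonempty proper subset of $F$. Build a spanning tree $T_0$ greedily, considering edges in order of decreasing $y_e$. Then $|T_0\cap A_t|=\operatorname{rk}A_t$ for every $t$.

By the matrix-tree theorem, $\det L=\sum_T\prod_{e\in T}c_e$, where $T$ ranges over the spanning trees of $H$. Keeping only the term of $T_0$ and applying (2), we get
$$\Psi(y)\ge\sum_{e\in T_0}y_e-\rho\sum_{e\in F}y_e=\int_0^M\bigl(\operatorname{rk}A_t-\rho|A_t|\bigr)\,dt\ge\gamma M.$$
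Hence $\Psi$ attains a minimum on the restricted set. By invariance, this is a global minimum on $\mathbb R^F$. At that point,
$$0=\frac{\partial\Psi}{\partial y_e}=c_e\,b_e^{\mathsf T}L^{-1}b_e-\rho,$$
which proves (3). Fix this choice of $c$ and $L$.

**Step 3: a demand of least energy.** Let $\alpha:X\to\mathbb R$ have integer sum. We show that $(H,\alpha)$ has an $s$-solution.

Among all $z\in\mathbb R^{X\setminus\{x_0\}}$ with $z(v)\equiv\alpha(v)\pmod1$ for every $v\ne x_0$, choose one minimizing
$$Q(z)=z^{\mathsf T}L^{-1}z.$$
The minimum exists because $Q$ is positive definite and $z$ ranges over a translate of the integer lattice. Define the corresponding electrical flow by
$$\theta_e=c_e\,b_e^{\mathsf T}L^{-1}z.$$
Then $\sum_e\theta_eb_e=LL^{-1}z=z$, so $\partial\theta(v)\equiv\alpha(v)$ for all $v\ne x_0$. The congruence also holds at $x_0$, because $\partial\theta$ has sum zero and $\alpha$ has integer sum.

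Each $b_e$ is an integer vector, so $z+b_e$ and $z-b_e$ were candidates in the minimization. Thus
$$0\le Q(z\pm b_e)-Q(z)=\pm2\,b_e^{\mathsf T}L^{-1}z+b_e^{\mathsf T}L^{-1}b_e.$$
Multiplying by $c_e$ and using (3) gives $0\le\pm2\theta_e+\rho$. Therefore $|\theta_e|\le\rho/2\le s$.

**Step 4: the extension.** Let $\theta'$ be an $s$-solution for $(G/X,\beta/X)$. Regard it as a function on $E(G)$ that vanishes on $F$. For $v\in X$, put
$$\alpha(v)=\beta(v)-\partial\theta'(v).$$
The congruence at the contracted vertex says exactly that $\alpha$ has integer sum. Step 3 gives an $s$-solution for $(H,\alpha)$. Using it on $F$, and $\theta'$ on all other edges, gives an $s$-solution for $(G,\beta)$. ∎

## 4. Combining linking and contraction

**Proposition 8.** Let $k\ge3$ be odd, let $N\ge2$, and put $s=\frac{N-1}{kN}$. If $G$ is odd-$k$-edge-connected and has at most $N$ odd vertices, then $(G,\frac12\deg)$ has an $s$-solution.

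*Proof.* We use induction on $|V(G)|$, with $k$ and $N$ fixed. If $G$ has no odd vertex, take $\theta=0$.

Otherwise, take the trails and the graph $G^\circ$ from Lemma 6. This graph is loopless and has $n$ vertices, where $2\le n\le N$. Its degrees are odd, and hence at least $k$. Since $(n-1)/n\le(N-1)/N$,
$$|E(G^\circ)|\ge\frac{kn}{2}\ge\frac{n-1}{2s}.$$
Let $X\subseteq V(G^\circ)$ be given by Proposition 7.

Every cut of $G^\circ/X$ is a cut of $G^\circ$, so $G^\circ/X$ is odd-$k$-edge-connected. It has fewer than $n$ vertices, so the induction hypothesis applies to it. The degree of its contracted vertex has the same parity as $\sum_{v\in X}\deg_{G^\circ}v$. The solution given by induction is therefore an $s$-solution for $(G^\circ/X,(\frac12\deg_{G^\circ})/X)$. By Proposition 7, it extends to an $s$-solution $\theta^\circ$ for $(G^\circ,\frac12\deg_{G^\circ})$.

Now direct each open trail of $G$ in the same way as its edge in $G^\circ$, and give all its edges the value of $\theta^\circ$ on that edge. Give the edges of closed trails the value 0. Call the resulting function $\theta$.

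A passage of a trail through a vertex contributes nothing to $\partial\theta$. Thus $\partial\theta(v)=0$ at even vertices, and $\partial\theta(v)=\partial\theta^\circ(v)\equiv\frac12\pmod1$ at odd vertices. ∎

The following standard rounding argument turns solutions into flows and orientations.

**Lemma 9.** Suppose $\eta\in[-\frac12,\frac12]^E$ and $\frac12\deg v+\partial\eta(v)$ is an integer for every $v$. Then there is $\sigma\in\{-\frac12,\frac12\}^E$ with $\partial\sigma=\partial\eta$. Moreover, $G$ has an orientation in which every $v$ has out-degree $\frac12\deg v+\partial\eta(v)$.

*Proof.* Put $h=\eta+\frac12\in[0,1]^E$. If $\deg^-v$ denotes the in-degree in the reference orientation, then
$$\partial h(v)=\partial\eta(v)+\tfrac12\deg v-\deg^-v\in\mathbb Z.$$
The incidence matrix of a directed graph is totally unimodular. Hence the nonempty polytope $\{x\in[0,1]^E:\partial x=\partial h\}$ contains an integer point $x$. Put $\sigma=x-\frac12$, so that $\partial\sigma=\partial\eta$.

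Reverse the edges on which $\sigma$ is negative. In the resulting orientation, out-degree minus in-degree equals $2\partial\eta(v)$ at every $v$, which gives the stated out-degrees. ∎

## 5. Proofs of the results

**Proof of Theorem 1.** Take $s$ and $\theta$ from Proposition 8, and note that $s<1/3$. Lemma 9 with $\eta=\theta$ gives $\sigma$ such that
$$\partial(\sigma-\theta)=0,\qquad \tfrac12-s\le|\sigma_e-\theta_e|\le\tfrac12+s.$$
Dividing $\sigma-\theta$ by $\frac12-s$ gives a circular $r$-flow with
$$r=1+\frac{1/2+s}{1/2-s}=\frac2{1-2s}=\frac{2kN}{(k-2)N+2}.\qquad∎$$

**Proof of Theorem 2.** Put $q=2p+1$ and $k=4p+3$. Proposition 8 gives $\theta$ with $|\theta_e|<1/k<1/(2q)$ and $\partial\theta\equiv\frac12\deg\pmod1$.

Since $q$ is odd, $\frac12\deg v+q\,\partial\theta(v)$ is an integer for every $v$. Apply Lemma 9 to $\eta=q\theta$. In the resulting orientation, out-degree minus in-degree at $v$ equals $q\cdot2\partial\theta(v)$. This is a multiple of $q$, because $2\partial\theta(v)$ is an integer.

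Thus $\lambda_o(p)\le4p+3$. Every $(4p+2)$-edge-connected graph is odd-$(4p+3)$-edge-connected, so $\lambda(p)\le4p+2$.

For the lower bounds we use the graphs of [6] described in Section 1. The $4p$-edge-connected examples are odd-$(4p+1)$-edge-connected, so $\lambda_o(p)\ge4p+3$ for $p\ge3$. The $(4p+1)$-edge-connected examples give $\lambda(p)\ge4p+2$ for $p\ge5$. ∎

**Proof of Corollary 3.** For the first four rows, apply Theorem 1 with $k=3$, $5$, $7$ and $4p+3$. The last choice gives
$$\phi<2+\frac4{4p+1}<2+\frac1p.$$

For the fifth row, it suffices to consider a connected plane graph $P$ with at least one edge and odd-girth at least $4p+3$. A cut of its dual $P^*$ corresponds to an edge-disjoint union of cycles of $P$. If the cut is odd, one of these cycles is odd. Hence $P^*$ is odd-$(4p+3)$-edge-connected, and $\phi(P^*)<2+1/p$.

By planar duality, $\phi(P^*)$ is the circular chromatic number of $P$ [14]. A graph has circular chromatic number at most $2+1/p$ exactly when it has a homomorphism to $C_{2p+1}$. ∎

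**Proof of Theorem 4.** Put $s=1/(2q)$. We first show, by induction on $n=|V|$, that $(G,\beta)$ has an $s$-solution whenever $\beta$ has integer sum. For $n=1$, take $\theta=0$. For $n\ge2$, there are at least $q(n-1)$ non-loop edges, so Proposition 7 supplies a set $X$. The images of the $q$ trees in $G/X$ are edge-disjoint, connected and spanning. Thus induction gives a solution for $(G/X,\beta/X)$, and it extends to $G$.

Now take $\beta=(a-\frac12\deg)/q$, whose sum is an integer by hypothesis. An $s$-solution $\theta$ satisfies
$$\tfrac12\deg v+q\,\partial\theta(v)\in a(v)+q\mathbb Z.$$
Lemma 9 with $\eta=q\theta$ gives the required orientation.

For sharpness, let $q=2p+1$. The graph $K_{4p}$ decomposes into $2p=q-1$ Hamilton paths. Choose $a$ with $2a(v)\equiv\deg v\pmod q$. This satisfies the sum condition and asks for a modulo $q$-orientation.

In such an orientation, out-degree minus in-degree would be an odd multiple of $q$ of absolute value at most $4p-1$, and hence equal to $\pm q$. Exactly $2p$ vertices would have each sign. The cut between the two classes would then need at least $2p(2p+1)$ edges, but it has only $4p^2$. ∎

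## 6. What remains open

The results above leave $\lambda(p)\in\{4p+1,4p+2\}$ for $p=3,4$. They do not determine either threshold for $p=1,2$, and they do not prove Tutte's 3-flow or 5-flow conjecture. The Jaeger–Zhang conjecture asserts that planar graphs of odd-girth at least $4p+1$ have a homomorphism to $C_{2p+1}$. Corollary 3 leaves only the case of odd-girth exactly $4p+1$.
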